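# The Muskat problem with surface tension is well-posed for Reifenberg flat interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove existence, uniqueness, stability and instant smoothing for the Muskat problem with surface tension when the initial interface is only Reifenberg flat. The interface need not be a graph and may have infinite area. The dimension, the viscosities, the density contrast and the rigid walls are arbitrary, and the one-phase Hele-Shaw problem is included. For graphs, the result covers the critical classes $C^1$ and $H^{1+d/2}$, and data that are small in $\dot B^1_{\infty,\infty}$, with no bound on the slope. Without gravity and walls, interfaces that are flat at all scales give global solutions. We also show that a large Lipschitz graph can overturn instantly.

## 1. Introduction

### The problem

Let $n=d+1\ge2$, write $x=(y,z)\in\mathbb R^d\times\mathbb R$, and let $D\subset\mathbb R^n$ be open and connected. An *interface* is a nonempty closed set $\Sigma\subset D$, together with a partition of $D\setminus\Sigma$ into open sets $\Omega^\pm$ with $\Sigma=D\cap\partial\Omega^\pm$. If $\Sigma$ is smooth, $\nu$ is the unit normal pointing into $\Omega^+$, $A$ is the second fundamental form, and $H=\operatorname{div}_\Sigma\nu$. The normal velocity $V$ is determined by
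$$\Delta q^\pm=0\ \text{ in }\Omega^\pm,\qquad q^--q^+=H+\varrho z,\quad V=-\mu_-^{-1}\partial_\nu q^-=-\mu_+^{-1}\partial_\nu q^+\ \text{ on }\Sigma, \tag{1.1}$$
with no flux through $\partial D$. Here $\varrho\in\mathbb R$, $\mu_->0$ and $\mu_+\ge0$. We normalize $\mu_++\mu_-=1$. The case $\mu_+=0$ is the one-phase problem: then $q^+=0$ and the last equality is dropped.

Put $k=1/\mu_\pm$ in $\Omega^\pm$, and $k\equiv1$ if $\mu_+=0$. A *potential* is a function in $H^1_{\rm loc}(D)$, which is required to vanish in $\Omega^+$ if $\mu_+=0$. Harmonicity and the flux conditions mean that $\int_Dk\nabla q\cdot\nabla\varphi=0$ for all test potentials $\varphi$, with $\nabla q$ taken phase by phase. We treat two settings.

* **(F) Finite energy.** $D$ and $\varrho$ are arbitrary, $\nabla q\in L^2(D)$, and the test potentials are those with $\nabla\varphi\in L^2(D)$.
* **(G) Whole space.** $D=\mathbb R^n$, $\varrho=0$, and test potentials have compact support. The fluid is at rest at infinity, in the sense that $\rho^{-n}\int_{B_\rho}|\nabla q|^2=O(\rho^{-1/2})$ as $\rho\to\infty$.

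The natural scaling is $(x,t)\mapsto(\ell x,\ell^3t)$. For graphs $z=\eta(t,y)$, the spaces $\dot W^{1,\infty}$, $\dot H^{1+d/2}$ and the larger space $\dot B^1_{\infty,\infty}$ are critical.

### Previous results

For smooth data see Escher–Simonett [5]. H. Q. Nguyen [12] proved local well-posedness for graphs in the subcritical spaces $H^s$, $s>1+d/2$, with general viscosities and walls. Matioc–Matioc [11] treated subcritical $L^p$-Sobolev spaces for $d=1$.

At critical regularity, the known well-posedness results concern $d=1$, equal viscosities and no walls, where there is an explicit contour equation. Chen–Hu–Nguyen [3] allow Lipschitz data that are close to a smooth function in $\dot B^1_{\infty,\infty}$, with a threshold depending on the slope. Lazar [9] obtains global solutions for regular data that are small in a critical norm.

For general viscosities and walls, the result closest to the Lipschitz threshold is that of Chen–Hu–Nguyen [4]. It requires $\eta_0\in H^1$ and a modulus of continuity $|\log r|^{-\varkappa}$, $\varkappa>1$, for $\nabla\eta_0$. They note that their method does not appear to close in the Lipschitz class.

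For one phase, self-similar solutions have been constructed from nearly flat corners [1] and circular cones [14].

### New results

Following Reifenberg [13], we call $\Sigma$ **$(\varepsilon,R)$-flat** if $\operatorname{dist}(\Sigma,\partial D)\ge R$ and, for all $x\in\Sigma$ and $0<r\le R$, there is a unit vector $e$ with
$$\{x'\in B_r(x):\ \pm(x'-x)\cdot e>\varepsilon r\}\subset\Omega^\pm .$$

In setting (G) we take $R=\infty$, and $\mathcal R(\varepsilon,R,N)$ is the class of all $(\varepsilon,\infty)$-flat interfaces; $N$ plays no role.

In setting (F) we take $R\le1$ and need a condition at infinity. Let $\mathcal Q_r$ be the grid of cubes of side $r$, and set
$$\beta^0(x,r)=\inf_P\Big\{r^{-n}|(\Omega^-\triangle P)\cap B_r(x)|+|\varrho|\,r\sup_{\partial P\cap B_r(x)}|z|\Big\},$$
where $P$ ranges over half-spaces and $\sup\emptyset=0$. Then $\mathcal R(\varepsilon,R,N)$ is the class of $(\varepsilon,R)$-flat interfaces with
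$$\sup_\Sigma|\varrho z|\le N,\qquad \sum_{Q\in\mathcal Q_r}\ \sup_{\Sigma\cap Q}\beta^0(\cdot,r)^2\le Nr^{-d-1/8}\quad(0<r\le R). \tag{1.2}$$
For small $\varepsilon$, condition (1.2) holds with some $N$ if $\Sigma$ is compact (Lemma 4(a)) or the graph of a bounded $H^1$ function (Section 6).

Let $\mathbf d(\Sigma,\Sigma')$ be the norm of the sequence $(|(\Omega^-\triangle\Omega'^-)\cap Q|)_{Q\in\mathcal Q_1}$, taken in $\ell^2$ in (F) and in $\ell^\infty$ in (G). Classical solutions are defined in Section 2. They include all smooth compact solutions and all graph solutions in $C^1_tH^\infty_y$.

**Theorem 1.** There are $0<\varepsilon_0<\varepsilon_1$ and $C$, depending only on $d$ and $\mu_\pm$, with the following property. Let $\Sigma_0\in\mathcal R(\varepsilon,R,N)$ with $0<\varepsilon\le\varepsilon_0$.

(a) *Existence.* There is a smooth classical solution on $(0,T]$, where $T>0$ depends only on $d,\mu_\pm,\varepsilon,R,N,\varrho$. In (G) it is global. It satisfies $\mathbf d(\Sigma_t,\Sigma_0)\to0$ as $t\to0$, stays in a fixed class $\mathcal R(C\varepsilon,R/4,N')$, and obeys
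$$d_{\rm Hausdorff}(\Sigma_t,\Sigma_0)\le C\varepsilon t^{1/3},\qquad|\nabla^mA|\le C_m\varepsilon\,t^{-(m+1)/3}\quad(m\ge0).$$

(b) *Uniqueness.* It is the only classical solution that stays in some class $\mathcal R(\varepsilon_1,R',N')$ and converges to $\Sigma_0$ in $\mathbf d$.

(c) *Stability.* For two sufficiently close data in $\mathcal R(\varepsilon,R,N)$,
$$\mathbf d(\Sigma_t,\Sigma_t')\le C'\,\mathbf d(\Sigma_0,\Sigma'_0)^{1/(2n)},$$
uniformly over the class and over bounded time intervals.

The theorem covers all compact $C^1$ hypersurfaces, nearly flat corners, and flat snowflakes of Hausdorff dimension greater than $d$. Two consequences are immediate.

* In (G), if $\Sigma_0$ and its phases are invariant under a similarity $\ell O$, then $\Sigma_{\ell^3t}=\ell O\Sigma_t$. So every sufficiently flat cone or logarithmic spiral generates a unique self-similar flow (rotating, in the case of a spiral).
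* A compact solution that stays bounded and $(\varepsilon_0,R)$-flat, for a fixed $R$, cannot become singular.

Flatness is also necessary for small scale-invariant bounds. Indeed, suppose $\Sigma_t$ is $(\varepsilon,t^{1/3})$-flat and $|V|\le\varepsilon t^{-2/3}$. Integrating in time shows that $\Sigma_0$ is $C\varepsilon$-flat at small scales.

For a continuous function $\eta$, define the Zygmund seminorm
$$Z_R(\eta)=\sup_{0<|v|\le R}|v|^{-1}\|\eta(\cdot+v)+\eta(\cdot-v)-2\eta\|_\infty .$$

**Theorem 2.** There is $c_0=c_0(d,\mu_\pm)>0$ with the following property. Let $\Sigma_0$ be the graph of $\eta_0$, with $\Omega^-$ below it, and let $Z_R(\eta_0)\le\varepsilon\le c_0$. In (F), assume also that $\eta_0\in H^1$ and $\operatorname{dist}(\Sigma_0,\partial D)>0$.

Then Theorem 1 applies. For a positive time, and for all time in (G), the solution is the graph of a smooth function $\eta(t)$ with $|\eta(t)-\eta_0|\le C\varepsilon t^{1/3}$.

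If $\eta_0$ is Lipschitz, then
$$\|\nabla\eta(t)\|_\infty\le\|\nabla\eta_0\|_\infty+C\varepsilon(1+\|\nabla\eta_0\|_\infty),$$
and in (F) we have $\eta\in C([0,T];H^1)$. If in addition $\nabla\eta_0$ is uniformly continuous, then $\nabla\eta\in C([0,T];L^\infty)$.

We have $Z_R(\eta_0)\to0$ as $R\to0$ if $\nabla\eta_0$ is uniformly continuous or if $\eta_0\in H^{1+d/2}$. So Theorem 2 removes the logarithm from [4], and it gives a unique smooth solution at the endpoint excluded in [12]. It also allows unbounded slopes that are small in BMO.

The smallness of $Z_R$ cannot be replaced by a Lipschitz bound.

**Theorem 3.** In (F), suppose $D\supset\{|z|<1\}$. There is a compactly supported Lipschitz function $\eta_0$ to which Theorem 1 applies, such that $\nu\cdot e_n<0$ somewhere on $\Sigma_t$ for every small $t>0$. The mollifications of $\eta_0$ are bounded in $H^1\cap W^{1,\infty}$, but the lifespans of their smooth graph solutions tend to zero.

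We do not claim that the $H^{1+d/2}$ or Zygmund norms are propagated, and stability is proved in the metric $\mathbf d$. The critical quantity that is propagated is flatness.

### Method

At time $r^3$ we write the solution as a normal graph over a mollification of $\Sigma_0$ at scale $r$. Passing from scale $r$ to scale $Kr$ shrinks the normalized $L^1$ distance between interfaces by a factor $K^{-3/4}$. The linearized flow maps $L^1$ to Hölder spaces, up to a small error, with a constant independent of $K$. For large $K$ the passage between scales is therefore a contraction. The errors from different scales sum geometrically, so no Dini condition is needed. A Morrey estimate for the Darcy flow controls the nonlocal interactions, uniformly in the number of scales.

Hershkovits [6] used smooth approximations at each scale to flow Reifenberg sets by mean curvature, which is a local equation with a maximum principle. Koch–Lamm [7] treated local higher-order flows with small Lipschitz data.

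## 2. Norms and geometry

Constants $C,c$ depend only on $d$, $\mu_\pm$ and a Hölder index $s$. Constants $C_K$ may also depend on $K$. "Small" means smaller than such a constant.

We use thresholds $\varepsilon_1\ll\varepsilon_2\ll\varepsilon_3\ll\varepsilon_*$ depending only on $d,\mu_\pm$. **Flat** means $(\varepsilon_*,R/64)$-flat. Put $p=d/2+1/4$.

### Gauges

A *gauge* is a pair $(\omega,\lambda)$ of the following kind.

* $\lambda(r)=\iota r^\gamma$ with $d/2\le\gamma\le d/2+1/16$. Here $\iota>0$ in (F) and $\iota=0$ in (G).
* $\omega:\mathbb R^n\times(0,R]\to[1,\infty)$ satisfies
$$\omega(x,r)\le2\Big(\frac{r+r'+|x-x'|}{\min(r,r')}\Big)^{1/16}\omega(x',r')\qquad(|x-x'|\le R). \tag{2.1}$$
In (F) we also require $\omega(\cdot,R)$ to be bounded.

A gauge is *standard* if $\omega\equiv1$ and $\gamma=d/2+1/16$. Other gauges are used only in Section 6. The constants do not depend on the gauge.

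For a function $a\ge0$ on a subset of $\mathbb R^n$, set
$$[a]_r=\sup_x\omega(x,r)a(x)+\lambda(r)\Big(\sum_{Q\in\mathcal Q_r}\sup_Qa^2\Big)^{1/2}.$$
If $b(x)\le\sup_{|x'-x|\le Kr}a(x')$ and $Kr\le R$, then $[b]_r\le C_K[a]_r$. Thus local estimates imply estimates in $[\cdot]_r$, and we use this without comment.

A scale $r$ is *admissible* if
$$r\le10^{-6}R,\qquad|\varrho|r^2\le1,\qquad\omega(\cdot,r)(r/R)^p\le\lambda(r).$$
By (2.1), all sufficiently small scales are admissible. In (G), all scales are.

For $s\ge2$ and a point $x$ of an interface $S$, define
$$\beta^s(x,r)=\inf\Big\{\|f\|_{C^s(B_1^d)}+|\varrho|\,r\sup_{\partial P\cap B_r(x)}|z|\Big\}.$$
The infimum is over half-spaces $P$ with $x\in\partial P$ and functions $f$ with the following property: after dilating $B_r(x)$ to unit size, $S$ is the graph of $f$ over $\partial P$ in this ball, with $\Omega^-$ on the side of $P$. Put
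$$\mathbf A^s_r(S)=[\beta^s(\cdot,r)]_r\quad(s=0\text{ or }s\ge2),\qquad \mathbf d_r(S,S')=\big[r^{-n}|(\Omega_S^-\triangle\Omega_{S'}^-)\cap B_r(\cdot)|\big]_r .$$
In a standard gauge, each $\mathbf d_r$ is equivalent to $\mathbf d$.

**Definition.** A *classical solution* on an interval $I$ is a $C^1$ family of hypersurfaces that satisfies (1.1), is continuous for $\mathbf d$, and has
$$\lim_{r\to0}\sup_{t\in I'}\mathbf A^{9/2}_r(\Sigma_t)=0$$
in a standard gauge, for every compact $I'\subset I$.

### Reference surfaces

A flat interface $M$ is a *$\delta$-reference at scale $r$* if $r$ is admissible and $\mathbf A_r^{s+2}(M)+|\varrho|r^2\le\delta$, where $\delta$ is small. For a function $h$ on $M$, write
$$M[h]=\{x+rh(x)\nu(x):x\in M\},\qquad\|h\|_s=\big[\|h\|_{C^s(M\cap B_r(\cdot))}\big]_r,\qquad\|h\|_*=\big[\|h\|_{L^1(M\cap B_r(\cdot))}\big]_r .$$
The balls are centred on $M$, and the local norms are computed after dilation to unit size. Let $X^s$ be the Banach space with norm $\|\cdot\|_s$.

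**Lemma 4.** Let $S,S'$ be flat and let $s\ge2$. In (b)–(f), assume that the norms and distances on the right-hand sides are small, depending on $K$ in (b) and (f). In (b), (c), (d) and (f), the scales are admissible.

(a) For $r\le\rho\le CR$, the set $S\cap B_\rho(x)$ meets at most $C(\rho/r)^{d+1/8}$ cubes of $\mathcal Q_r$.

(b) For $K\ge1\ge\theta$,
$$\mathbf A^0_r(S)\le C\mathbf A^s_r(S),\qquad\mathbf A^s_{Kr}(S)\le C_K\mathbf A^s_r(S),\qquad\mathbf A^s_{\theta r}(S)\le C\theta^{1/2}\mathbf A^s_r(S).$$

(c) Let $S$ be $(\varepsilon,R')$-flat with $\varepsilon\le\varepsilon_3$ and $R'\ge R/16$. There is a smooth $(C\varepsilon,R'/2)$-flat interface $M_r(S)$, within Hausdorff distance $C\varepsilon r$ of $S$, such that
$$\mathbf A_r^{s+2}(M_r(S))+\mathbf d_r(M_r(S),S)\le C\mathbf A^0_r(S).$$

(d) Let $M$ be a $\delta$-reference at scale $r$, and let $\|h\|_s,\|h'\|_s$ be small. Then
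$$\mathbf A^s_r(M[h])\le C(\delta+\|h\|_s),\qquad\mathbf d_r(M[h],M[h'])\simeq\|h-h'\|_* .$$
If $M$ is $(\varepsilon,R')$-flat, then $M[h]$ is $(C(\varepsilon+\delta+\|h\|_s),R'/2)$-flat. Conversely, any interface $\tilde S$ for which $a=\mathbf A_r^s(\tilde S)+\mathbf d_r(\tilde S,M)$ is small has the form $M[h]$ with $\|h\|_s\le C(a+\delta)$.

(e) $\mathbf d_{Kr}(S,S')\le CK^{-3/4}\mathbf d_r(S,S')$ for $1\le K\le R/r$.

(f) Let $M,\tilde M$ be $\delta$-references at scales $r$ and $Kr$. Suppose $M[h]=\tilde M[\tilde h]$ and $M[h']=\tilde M[\tilde h']$, where $\delta$ and the four $X^s$ norms are small. Then
$$\|\tilde h-\tilde h'\|_{s-1}\le C_K\|h-h'\|_{s-1}.$$

The constants in the flatness assertions do not depend on $s$.

*Proof.* Take $r=1$.

(a) If $\varepsilon_*\le\theta$, flatness lets us cover $S\cap B_\rho(x)$, for $x\in S$ and $\rho\le R/64$, by $C\theta^{-d}$ balls of radius $\theta\rho$ centred on $S$. Fix $\theta$ with $C\le\theta^{-1/8}$ and iterate.

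(b) The first inequality is immediate.

For the second it suffices to treat $K\le2$. The set $S\cap B_8(x)$ lies in a thin slab and separates its two sides. The local graphs agree on overlapping unit balls, so their planes differ by at most $C\sup_{B_8(x)}\beta^s$. They therefore glue to a single graph in $B_K(x)$ with this bound.

For the third, use the tangent plane at $x$ to get $\beta^s(x,\theta)\le C\theta\beta^s(x,1)$. By (2.1), (a) and $\gamma\ge d/2$, changing the norm costs at most a factor $C\theta^{-1/16}$.

(c) Convolve $1-2\cdot1_{\Omega^-}$ with a radial mollifier supported in $B_{1/10}$. Near $S$, define the new phases by the sign of the result $\phi$. Away from $S$, leave them unchanged.

Suppose $x\in S$ and $|(\Omega^-\triangle P)\cap B_1(x)|\le b$ with $b$ small. Then $\partial P$ passes close to $x$. Moreover, $\phi$ is $C_mb$-close in $C^m(B_{9/10}(x))$ to the function obtained from $P$. That function is odd and monotone in the signed distance to $\partial P$, with nonzero derivative at $0$. By the implicit function theorem, $\{\phi=0\}\cap B_{4/5}(x)$ is a graph over $\partial P$ with $C^m$ norm at most $C_mb$.

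Taking $P$ from the flatness of $S$ gives the Hausdorff bound and flatness at scales up to $1/2$. Flatness at larger scales is inherited from $S$. Taking $P$ nearly optimal for $\beta^0$ and using (b) gives the displayed estimate.

(d) The direct assertions follow from the change of variables $(x,\tau)\mapsto x+\tau\nu(x)$. Flatness at scales above $1$ is inherited from $M$.

For the converse, each phase fills about half of any ball of radius at most $1$ centred on its interface. So smallness of $\mathbf d_1$ forces $\tilde S$ and $M$ to be close in Hausdorff distance.

Their phases agree outside the $1/4$-neighbourhood of $\tilde S\cup M$. Indeed, since $D$ is connected, each component of the remaining set has a boundary point $x$ at distance exactly $1/4$ from $\tilde S\cup M$. Disagreement on that component would put all of $B_{1/4}(x)$ in the symmetric difference.

Locally, both interfaces are graphs over planes. All norms on affine functions are equivalent, so the distance between these planes is controlled by the local volume difference and the two $\beta$-numbers. The implicit function theorem now gives $h$ and its bound.

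(e) As in (d), the symmetric difference $E$ lies in the unit neighbourhood of $S\cup S'$. By (a), $E\cap B_{CK}(x)$ meets at most $CK^{d+1/8}$ unit cubes. The supremum part of the norm therefore gains the factor $CK^{-n}K^{d+1/8}K^{1/16}$. By Cauchy–Schwarz, the $\ell^2$ part gains $CK^{-n}K^{d/2+1/16}K^\gamma$. Both are at most $CK^{-3/4}$.

(f) Put $j_h(x)=x+h(x)\nu(x)$. Let $\tilde\pi$ be the nearest point projection onto $\tilde M$ and $\tilde\tau$ the signed distance to it. Then
$$K\tilde h=(\tilde\tau\circ j_h)\circ(\tilde\pi\circ j_h)^{-1}.$$
In local charts, $\tilde\pi\circ j_h$ is $C^s$-close to the identity. Composition and inversion of such maps are Lipschitz in $C^{s-1}$ on bounded subsets of $C^s$. ∎

## 3. The Darcy flow

In Sections 3 and 4, $s\in\{7/2,9/2,\dots\}$ and $M$ is a $\delta$-reference at scale $r$. Put $L=R/(64r)$ and rescale to $r=1$. The new gravity coefficient satisfies $|\varrho|\le\delta$, and admissibility gives $\omega L^{-p}\le C\lambda$.

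For vector fields, define
$$\|F\|_{\mathcal M}=\sup_{x\in M,\ 1\le\rho\le L}\omega(x)\rho^{-p}\|F\|_{L^2(B_\rho(x))}+\lambda\|F\|_{L^2(D)},$$
$$|F|_{s-3}=\Big[\sum_\pm\|F\|_{C^{s-3}(B_2(\cdot)\cap\Omega^\pm)}\Big],\qquad\|F\|_Y=\|F\|_{\mathcal M}+|F|_{s-3}.$$
The balls are centred on $M$, and terms containing $\lambda$ are absent in (G).

Let $\mathcal U$ be the unit neighbourhood of $M$. Since $p>d/2+1/16+1/16$, Lemma 4(a) and (2.1) give
$$\|F\|_{\mathcal M}\le C|F|_{s-3}\qquad\text{if }\operatorname{supp}F\subset\mathcal U. \tag{3.1}$$

**Lemma 5.** Let $\|F\|_{\mathcal M}<\infty$. There is a potential $w$ whose gradient satisfies the condition on $\nabla q$ in (F) or (G), and such that
$$\int_D(k\nabla w+F)\cdot\nabla\varphi=0$$
for all test potentials. Its gradient $\mathcal TF=\nabla w$ is unique, and $\|\mathcal TF\|_{\mathcal M}\le C\|F\|_{\mathcal M}$. If $\operatorname{supp}F\subset\mathcal U$, then $\|\mathcal TF\|_Y\le C|F|_{s-3}$.

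*Proof.* We first use a compactness argument of the kind found in [2]. We claim that there is $\theta\in(0,1/4)$ such that, if $\varepsilon_*$ is small,
$$\|\nabla v\|_{L^2(B_{\theta\rho}(x))}\le\tfrac12\theta^p\|\nabla v\|_{L^2(B_\rho(x))} \tag{3.2}$$
for every solution $v$ of the homogeneous equation in $B_\rho(x)$, where $x\in M$ and $\rho\le L$.

Suppose not. After rescaling and rotating, we obtain counterexamples $v_j$ in $B_1$ with $\|\nabla v_j\|_2=1$, whose phases converge to half-balls. If $\mu_+>0$, normalize $v_j$ to have mean zero. By Poincaré's inequality, a subsequence converges weakly in $H^1$ and strongly in $L^2$ to a solution $v$ of the planar transmission or Dirichlet problem.

By reflection, $|\nabla v|\le C$ in $B_{1/2}$. In the Dirichlet case $v(0)=0$. Caccioppoli's inequality gives
$$\limsup_j\|\nabla v_j\|_{L^2(B_\theta)}\le C\theta^{-1}\|v-v(0)\|_{L^2(B_{2\theta})}\le C\theta^{n/2}.$$
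Since $p<n/2$, this is a contradiction for small $\theta$. This proves (3.2).

Now let $w$ solve the equation with source $F$. In $B_\rho(x)$, subtract the solution with zero boundary values, whose gradient has $L^2$ norm at most $C\|F\|_{L^2(B_\rho(x))}$. For $\phi(\rho)=\omega(x)\rho^{-p}\|\nabla w\|_{L^2(B_\rho(x))}$, (3.2) gives
$$\phi(\theta\rho)\le\tfrac12\phi(\rho)+C\|F\|_{\mathcal M}\qquad(1\le\rho\le L). \tag{3.3}$$

In (F), Lax–Milgram gives existence, uniqueness and $\|\nabla w\|_2\le C\|F\|_2$. Admissibility then gives $\phi(L)\le C\lambda\|F\|_2$. Iterating (3.3) proves the Morrey bound.

In (G), $\phi$ is bounded at infinity, so we may iterate (3.3) from arbitrarily large radii. This gives both the bound and uniqueness. For existence, truncate $F$ to large balls, solve with finite energy, and take a weak limit.

The last assertion follows from (3.1) and the classical local Schauder estimate for transmission and Dirichlet problems on a uniformly smooth interface (see [8, Ch. 3]):
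$$\sum_\pm\|\nabla w\|_{C^{s-3}(B_2\cap\Omega^\pm)}\le C\|\nabla w\|_{L^2(B_3)}+C\sum_\pm\|F\|_{C^{s-3}(B_3\cap\Omega^\pm)}.\qquad∎$$

Use coordinates $x+\tau\nu(x)$ in $\mathcal U$. Fix $\chi_0\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. For $g\in X^{s-2}$ put $Gg=1_{\Omega^-}\nabla(\chi_0(\tau)g(x))$. The pressure with jump $g$ has gradient $Gg+\mathcal T(kGg)$. Hence
$$\Lambda g=\mu_-^{-1}\,\nu\cdot\big(Gg+\mathcal T(kGg)\big)\big|_{\tau=0^-}$$
defines a bounded operator $X^{s-2}\to X^{s-3}$. Put $\mathcal L=-\Lambda\Delta_M$.

**Lemma 6.** For small $h\in X^s$, the flow of $M[h]$ is equivalent to
$$\partial_th+\mathcal Lh=\mathcal N(h). \tag{3.4}$$
The map $\mathcal N$ is analytic from a ball of fixed radius in $X^s$ to $X^{s-3}$, and
$$\|\mathcal N(0)\|+\|\mathcal N'(0)\|\le C\delta,\qquad\|\mathcal N''(h)\|\le C.$$
The gradient $U$ of the pulled-back pressure satisfies $\|U\|_Y\le C(\delta+\|h\|_s)$.

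*Proof.* Pull back by the map
$$\Psi(x+\tau\nu)=x+(\tau+\chi_0(\tau)h(x))\nu,$$
extended by the identity outside $\mathcal U$. Write $\det(D\Psi)D\Psi^{-1}D\Psi^{-T}=I+B(h)$. The matrix $B(h)$ is supported in $\mathcal U$, depends analytically on $(h,\nabla h)$, and vanishes for $h=0$.

The pulled-back pressure with jump $g$ satisfies
$$U=Gg+\mathcal T\big(kGg+kB(h)U\big).$$
By Lemma 5, this equation is solved by a Neumann series in $Y$, also for small complex $h$. The kinematic condition becomes
$$\partial_th=-\Lambda(h)g(h),\qquad\Lambda(h)g=\frac{\nu\cdot(I+B(h))U}{\mu_-\det D\Psi}\Big|_{\tau=0^-},$$
where $g(h)$ is the value of $H+\varrho z$ on $M[h]$.

Both $\Lambda(h)$ and $g(h)\in X^{s-2}$ are bounded holomorphic functions on a fixed ball of $X^s$. We have $\Lambda(0)=\Lambda$, $\|g(0)\|_{s-2}\le C\delta$, and
$$g'(0)=-\Delta_M-|A|^2+\varrho\,\nu\cdot e_n .$$
Cauchy's estimates complete the proof. ∎

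## 4. One step of the evolution

Choose a maximal $1$-separated set $\{x_i\}\subset M$, and regard sequences $(a_i)$ as functions on it. By Lemma 4(b), near each $x_i$ there are normal coordinates $(y,\tau)$, with $|y|<20$ and $|\tau|<2$, that are $C\delta$-close to an isometry in $C^{s+1}$. In this section $y$ denotes the local tangential coordinate, and $|D|=(-\Delta_y)^{1/2}$. A compactly supported function of $y$ in chart $i$ is identified with a function on $M$.

Take a uniformly regular partition of unity $\phi_i$ supported in $\{|y|\le2\}$. Take cutoffs $\psi\in C_c^\infty(B_5)$ and $\tilde\psi\in C_c^\infty(B_8)$, equal to $1$ on $B_4$ and $B_7$ respectively.

**Lemma 7.** If $u_i\in C^s$ is supported in $\{|y|\le5\}$ in chart $i$, then
$$\Big\|\mathcal L\sum_iu_i-\sum_i\tilde\psi|D|^3u_i\Big\|_{s-3}\le C\big[\delta\|u_i\|_{C^s}+\|u_i\|_{L^1}\big]. \tag{4.1}$$

*Proof.* Up to the error containing $\delta$, we may replace $-\Delta_Mu_i$ by $g_i=-\Delta_yu_i$. In the flat coordinates, define
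$$\pi_i=\mp\mu_\pm e^{-|\tau||D|}g_i\quad(\pm\tau>0),\qquad b_i=e^{-|\tau||D|}\nabla_y|D|u_i .$$
Then $\pi_i$ has jump $g_i$, the field $b_i$ is continuous, and
$$k\nabla\pi_i=(\partial_\tau b_i,-\operatorname{div}_yb_i).$$
If $\mu_+=0$, we use this identity only in $\Omega^-$, and we set the error fields below equal to zero in $\Omega^+$.

Put $\chi=\tilde\psi(y)\chi_0(\tau)$. The field $J_i=(\partial_\tau(\chi b_i),-\operatorname{div}_y(\chi b_i))$ is compactly supported and divergence free.

The difference $k\nabla(\chi\pi_i)-J_i$ is supported where $\nabla\chi\ne0$. This set is at distance at least $1/2$ from $\operatorname{supp}u_i\times\{0\}$, so there the kernels defining $\pi_i$ and $b_i$ from $u_i$ are smooth in each closed half-space. All piecewise $C^m$ norms of the difference are therefore at most $C_m\|u_i\|_{L^1}$.

Transport $\chi\pi_i$ to $\mathcal U$ by composition. Transport $J_i$ by the Piola transform, which keeps it divergence free. This adds an error of size $C\delta\|u_i\|_{C^s}$ in piecewise $C^{s-3}$. Put
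$$\Pi=\sum_i\chi\pi_i,\qquad F=k\nabla\Pi-\sum_iJ_i .$$
Then $|F|_{s-3}$ is bounded by the right side of (4.1).

The pressure with jump $\sum g_i$ has gradient $\nabla\Pi+\mathcal TF$. Also $k\partial_\nu\Pi=\sum\tilde\psi|D|^3u_i$ at $\tau=0^-$. Lemma 5 now gives (4.1). ∎

**Lemma 8.** The operator $-\mathcal L$, with domain $X^s$, is sectorial in $X^{s-3}$, with uniform constants. For $\frac12\le t\le1$,
$$\|e^{-t\mathcal L}f\|_s\le C\|f\|_*+C\delta\|f\|_{s-3}. \tag{4.2}$$

*Proof.* Let $|\arg\zeta|\le3\pi/4$ and $|\zeta|\ge\zeta_0\ge1$. The symbol of $R_\zeta=(\zeta+|D|^3)^{-1}$ satisfies
$$|\partial_\xi^\alpha(\zeta+|\xi|^3)^{-1}|\le C_\alpha(|\zeta|+|\xi|^3)^{-1}|\xi|^{-|\alpha|}.$$
We use the standard Hölder resolvent estimate
$$|\zeta|\,\|R_\zeta f\|_{C^{s-3}}+\|R_\zeta f\|_{C^s}\le C\|f\|_{C^{s-3}} \tag{4.3}$$
and the bound $\|R_\zeta\|_{L^1\to L^1}\le C/|\zeta|$. On $\{|y|\ge1\}$, the kernels of $R_\zeta$ and $|D|^3R_\zeta$ are $O(1/|\zeta|)$ in every $C^m$.

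*Surjectivity.* Put $W_i=R_\zeta(\phi_if)$ and $P_\zeta f=\sum_i\psi W_i$. Then
$$(\zeta+\tilde\psi|D|^3)(\psi W_i)=\phi_if+(\tilde\psi-\psi)|D|^3W_i-\tilde\psi|D|^3((1-\psi)W_i).$$
The last two terms involve only the kernels on $\{|y|\ge1\}$. By Lemma 7, $(\zeta+\mathcal L)P_\zeta=I+E_\zeta$, where
$$\|E_\zeta f\|_{s-3}\le C\delta\|f\|_{s-3}+C|\zeta|^{-1}\|f\|_* . \tag{4.4}$$
For small $\delta$ and large $\zeta_0$, this gives a right inverse satisfying the analogue of (4.3).

*Injectivity.* Suppose $(\zeta+\mathcal L)w=0$ with $w\in X^s$. Split $\{x_i\}$ into boundedly many $100$-separated families. For one such family $I$, write
$$w=\sum_{j\in I}\psi_jw+\sum_i\phi_iw',\qquad w'=\Big(1-\sum_{j\in I}\psi_j\Big)w,$$
where $\psi_j$ is $\psi$ in chart $j$. Apply Lemma 7 to both sums and multiply by $\phi_j$, $j\in I$.

The function $w'$ vanishes within distance $1$ of $\operatorname{supp}\phi_j$. The commutator $[|D|^3,\phi_j]$ maps $C^{s-1}$ to $C^{s-3}$. Hence
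$$(\zeta+|D|^3)(\phi_jw)=e_j,\qquad\big[\|e_j\|_{C^{s-3}}\big]\le C\delta\|w\|_s+C\|w\|_{s-1}.$$
Apply (4.3) and sum over the families:
$$|\zeta|\|w\|_{s-3}+\|w\|_s\le C\delta\|w\|_s+C\|w\|_{s-1}.$$
Since $\|w\|_{s-1}\le C\|w\|_s^{2/3}\|w\|_{s-3}^{1/3}$, it follows that $w=0$ when $\zeta_0$ is large.

*Smoothing.* Insert $(\zeta+\mathcal L)^{-1}=P_\zeta-(\zeta+\mathcal L)^{-1}E_\zeta$ into the contour integral for $e^{-t\mathcal L}$. The first term gives $\sum\psi e^{-t|D|^3}(\phi_if)$, whose $X^s$ norm is at most $C\|f\|_*$. The second is bounded using (4.4). ∎

For functions on $(0,T]$, $T\le1$, let
$$\|u\|_{\mathbb E^s}=\sup_t\|u(t)\|_s+\sup_{t'<t}\Big(\frac{t'}{t-t'}\Big)^{1/3}\|u(t)-u(t')\|_s .$$
We use maximal regularity in weighted Hölder spaces for sectorial operators, whose domain need not be dense [10, §4.3]. It states that for $u_0\in X^s$ and $f\in\mathbb E^{s-3}$, Duhamel's formula gives the unique solution of $u'+\mathcal Lu=f$, $u(0)=u_0$, and
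$$\|u\|_{\mathbb E^s}\le C(\|u_0\|_s+\|f\|_{\mathbb E^{s-3}}). \tag{4.5}$$

**Proposition 9.** Let $a,\delta$ be small and $\|h_0\|_s,\|h_0'\|_s\le a$. Equation (3.4) has solutions $h,h'$ on $[0,1]$ with these data. On every initial subinterval, they are unique among solutions of small $\mathbb E^s$ norm. They satisfy
$$\|h\|_{\mathbb E^s}\le C(a+\delta),\qquad\|h-h'\|_{\mathbb E^s}\le C\|h_0-h_0'\|_s . \tag{4.6}$$
For $\frac12\le t\le1$,
$$\|h(t)\|_s\le C(\|h_0\|_*+\delta+a^2), \tag{4.7}$$
$$\|h(t)-h'(t)\|_s\le C\|h_0-h'_0\|_*+C(a+\delta)\|h_0-h_0'\|_s . \tag{4.8}$$

*Proof.* Lemma 6 gives
$$\|\mathcal N(h)-\mathcal N(h')\|_{\mathbb E^{s-3}}\le C(\delta+\|h\|_{\mathbb E^s}+\|h'\|_{\mathbb E^s})\|h-h'\|_{\mathbb E^s}.$$
Together with (4.5), the contraction principle yields existence, uniqueness and (4.6). For (4.7) and (4.8), apply (4.2) to the free part of Duhamel's formula and (4.5) to the integral. ∎

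## 5. Iteration over scales

**Lemma 10.** Let $S_t$ be a classical solution on $[t_0,t_1]$ that is $(\varepsilon_3,R/16)$-flat. Any classical solution on this interval with the same value at $t_0$ coincides with it. Moreover, in a standard gauge,
$$\mathbf A^{9/2}_\rho(S_{t_0+\rho^3})+\mathbf d_\rho(S_{t_0+\rho^3},S_{t_0})\to0\qquad(\rho\to0). \tag{5.1}$$

*Proof.* Take $M=M_r(S_{t_0})$ with $r$ small. By Lemma 4(d), for $t$ near $t_0$ each solution has the form $M[h(t)]$ with $\|h(t)\|_{9/2}$ small. By (3.4), $h$ is Lipschitz in time with values in $X^{3/2}$, with a small constant. By interpolation, it is small in $C^{1/3}_tX^{7/2}$. Proposition 9 with $s=7/2$ gives equality near $t_0$, and continuation gives it on $[t_0,t_1]$.

The Lipschitz bound also shows that the second term of (5.1) is $O(\rho^2)$. The first tends to zero by the definition of a classical solution. ∎

**Proposition 11.** For each $s\in\{9/2,11/2,\dots\}$ there are $K\ge2$ and $c_s,\sigma_s>0$ with the following property. Let $\Sigma_0$ be $(\varepsilon_2,R/4)$-flat. Suppose that every $r\le r_0$ is admissible and satisfies
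$$\mathbf A^0_r(\Sigma_0)+|\varrho|r^2\le\sigma\le\sigma_s .$$
Put $r_j=K^jr_0$ for integers $j\le0$.

(i) There is a classical solution on $(0,r_0^3]$ with
$$\mathbf A^s_r(\Sigma_{r^3})+\mathbf d_r(\Sigma_{r^3},\Sigma_0)\le C\sigma\qquad(0<r\le r_0). \tag{5.2}$$

(ii) Let $S_t$ be a classical solution starting at time $r_J^3$, and suppose
$$\mathbf A^s_{r_J}(S_{r_J^3})+\mathbf d_{r_J}(S_{r_J^3},\Sigma_0)\le c_s .$$
Then $\mathbf d_{r_0}(S_t,\Sigma_t)\le C(r_J/r_0)^{1/2}$ for as long as both are defined.

*Proof.* By Lemma 4(c), $M_j=M_{r_j}(\Sigma_0)$ is a $C\sigma$-reference at scale $r_j$. Sufficiently small graphs over it are $(\varepsilon_3,R/16)$-flat.

*The step map.* Let $S=M_j[h]$ with $\|h\|_s\le a$, where $a$ and $\sigma$ are small depending on $K$. By Lemma 4(c,d),
$$\mathbf A^s_{r_j}(S)+\mathbf d_{r_j}(S,\Sigma_0)\le C(a+\sigma).$$
By Lemma 4(b)–(e), we can write $S=M_{j+1}[\tilde h]$ with
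$$\|\tilde h\|_s\le C_K(a+\sigma),\qquad\|\tilde h\|_*\le CK^{-3/4}a+C\sigma .$$
Evolve $\tilde h$ from time $r_j^3$ to time $r_{j+1}^3$. In the units of $M_{j+1}$, this takes time $1-K^{-3}\in[\frac12,1]$. Call the result $\Phi_j(h)$. By (4.7),
$$\|\Phi_j(h)\|_s\le CK^{-3/4}a+C\sigma+C_K(a+\sigma)^2 .$$

For two such functions $h,h'$, Lemma 4(d,e,f) gives
$$\|\tilde h-\tilde h'\|_*\le CK^{-3/4}\|h-h'\|_{s-1},\qquad\|\tilde h-\tilde h'\|_{s-1}\le C_K\|h-h'\|_{s-1}.$$
Hence (4.8), with index $s-1$, gives
$$\|\Phi_j(h)-\Phi_j(h')\|_{s-1}\le\big(CK^{-3/4}+C_K(a+\sigma)\big)\|h-h'\|_{s-1}.$$

Here $C$ does not depend on $K$. Choose $K$ large, and then $a_s$ small and $C_1$ large. Whenever $C_1\sigma\le a\le a_s$, the maps $\Phi_j$ then preserve the bound $\|h\|_s\le a$ and satisfy
$$\|\Phi_j(h)-\Phi_j(h')\|_{s-1}\le K^{-1/2}\|h-h'\|_{s-1}. \tag{5.3}$$

*Proof of (i).* Take $a=C_1\sigma$. By (5.3), the limits
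$$h_j=\lim_{J\to-\infty}\Phi_{j-1}\circ\dots\circ\Phi_J(0)$$
exist in $X^{s-1}(M_j)$. Lower semicontinuity gives $\|h_j\|_s\le a$, and (5.3) gives $\Phi_j(h_j)=h_{j+1}$.

Concatenate the corresponding evolutions. Each is continuous in $X^{s-1}$ up to its endpoints, so the normal velocities match at the junctions. Estimate (5.2) and the remaining conditions for a classical solution follow from (4.6) and Lemma 4.

*Proof of (ii).* For small $c_s$ and $\sigma_s$, Lemma 4(d) gives $S_{r_J^3}=M_J[h']$ with $\|h'\|_s\le a_s$. By Lemma 10, $S_t$ is the solution obtained by iterating the step maps from $h'$. By (5.3) and (4.6),
$$\mathbf d_{r_j}(S_t,\Sigma_t)\le Ca_s(r_J/r_j)^{1/2}\qquad(r_{j-1}^3\le t\le r_j^3,\ j>J).$$
Now apply Lemma 4(e). ∎

### Proof of Theorem 1

We construct solutions and prove stability for all $\varepsilon\le\varepsilon_1$. We then take $\varepsilon_0=\varepsilon_1/C$, so that the solutions in (a) lie in the uniqueness class. Use the standard gauge, with $\iota=\varepsilon/\sqrt N$ in (F).

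**Existence.** By flatness and (1.2), Proposition 11 applies with $s=9/2$, $\sigma=C\varepsilon$ and some $r_0=r_0(\varepsilon,R,N,\varrho)$. In (G), $r_0$ is arbitrary. The solutions for different $r_0$ agree by (ii), so the solution is global.

For $t\simeq r_j^3$, the interface $\Sigma_t$ is a graph of norm at most $C\varepsilon$ over $M_j$. This gives the Hausdorff bound and $(C\varepsilon,R/4)$-flatness. By (5.2) and Lemma 4(e),
$$\mathbf d(\Sigma_t,\Sigma_0)\le C't^{1/4}\qquad(t\le r_0^3). \tag{5.4}$$

It remains to check (1.2) for $\Sigma_t$, uniformly in $t$. At scales $\rho\le t^{1/3}$, it follows from (5.2) and Lemma 4(b). For $t^{1/3}\le\rho\le R/4$, it follows from (5.2), Lemma 4(e) and
$$\beta^0_{\Sigma_t}(x,\rho)\le C\beta^0_{\Sigma_0}(x',2\rho)+\rho^{-n}|(\Omega_t^-\triangle\Omega_0^-)\cap B_\rho(x)|,$$
where $x'$ is a point of $\Sigma_0$ nearest to $x$.

**Smoothing.** Fix $s$ and $t$. Put $\rho_0=\theta t^{1/3}$ and $t_0=t-\rho_0^3$. By (5.2) and Lemma 4(b),
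$$\mathbf A^0_\rho(\Sigma_{t_0})+|\varrho|\rho^2\le C\varepsilon\theta^{1/2}\qquad(\rho\le\rho_0).$$
For small $\theta=\theta(s)$, Proposition 11(i) with index $s$ gives a solution starting from $\Sigma_{t_0}$.

This solution satisfies the hypothesis of (ii), with index $9/2$ and datum $\Sigma_{t_0}$, as $J\to-\infty$. By (5.1), so does $\Sigma_{t_0+\,\cdot}$. Hence the two coincide, and $\mathbf A^s_{\rho_0}(\Sigma_t)\le C_s\varepsilon$. This gives the curvature bounds. Smoothness in time follows from the equation.

**Stability.** Let $\varsigma=\mathbf d(\Sigma_0,\Sigma_0')$ be small. Since $\mathbf d_r\le C'r^{-n}\mathbf d$ for $r\le r_0$, we can choose $r_J\simeq\varsigma^{1/n}$ with $\mathbf d_{r_J}(\Sigma_0,\Sigma'_0)\le\varepsilon$.

By (5.2) for $\Sigma'_t$, part (ii) applies to $\Sigma_t'$. It gives $\mathbf d(\Sigma_t,\Sigma'_t)\le C'r_J^{1/2}$ for $t\ge r_J^3$. For $t\le r_J^3$, use (5.4) and the triangle inequality.

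**Uniqueness.** Take two solutions as in (b), and a class $\mathcal R(\varepsilon_1,R',N')$ containing both of them and $\Sigma_0$. Let $\mathcal S_t$ be the solution map constructed above for this class.

Let $S_t$ be either solution and let $t_0>0$. By (5.1) and Proposition 11(ii), $S_{t_0+t}=\mathcal S_t(S_{t_0})$ on a time interval independent of small $t_0$. Letting $t_0\to0$ and using stability gives $S_t=\mathcal S_t(\Sigma_0)$ for small $t$. So the two solutions agree for small times, and by Lemma 10 they agree afterwards. ∎

## 6. Graphs: proof of Theorem 2

In (F), decrease $R$ so that $R\le\min(1,\operatorname{dist}(\Sigma_0,\partial D))$. Let $\eta_r=\vartheta_r*\eta_0$, where $\vartheta$ is a radial mollifier supported in the unit ball. The Zygmund bound gives the standard estimates
$$|\eta_0-\eta_r|\le C\varepsilon r,\qquad|\nabla^2\eta_r|+|\partial_r\nabla\eta_r|\le C\varepsilon/r\qquad(r\le R). \tag{6.1}$$
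In particular, $\eta_0$ is bounded in (F). Define
$$\omega(x,r)=(1+|\nabla\eta_r(y)|^2)^{1/2}.$$
By (6.1), $\nabla\eta_r(y)$ varies at most logarithmically with scale and position. So (2.1) holds when $c_0$ is small.

Let $\ell_{y,r}$ be the first-order Taylor polynomial of $\eta_r$ at $y$. Then $|\eta_0-\ell_{y,r}|\le C\varepsilon r$ on $B_r(y)$. The *normal* distance between the two graphs is therefore at most $C\varepsilon r/\omega$. Hence $\Sigma_0$ is $(C\varepsilon,R)$-flat, and $\omega\beta^0\le C\varepsilon$ for small $r$. In (G) this holds for all $r$.

**Summability in (F).** Fix a cube $Q'\subset\mathbb R^d$ of side $r$ and an affine function $\ell$. Use $P=\{z<\ell\}$ for all cubes in the column above $Q'$. The volume terms in $\beta^0$, summed over this column, are at most
$$Cr^{-n}\|\eta_0-\ell\|_{L^1(3Q')}.$$
Take $\ell$ to be the mean of $\eta_0$ on $3Q'$. The gravity term is then nonzero for only boundedly many cubes in the column. Poincaré's inequality gives
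$$\sum_Q\sup_{\Sigma_0\cap Q}\beta^0(\cdot,r)^2\le C(1+\varrho^2)\|\eta_0\|_{H^1}^2\,r^{-d}. \tag{6.2}$$
This proves (1.2), and it does not use the Zygmund bound.

If $\eta_0$ is Lipschitz, only boundedly many cubes in each column meet $\Sigma_0$. We may then choose $\ell$ with the same mean and mean gradient as $\eta_0$ on $3Q'$. Since translations are continuous in $L^2$, this improves (6.2) to $o(r^{-d})$.

**The solution is a graph.** Apply Proposition 11 with $\sigma=C\varepsilon$ and the gauge $(\omega,\iota r^{d/2})$. In (F) we take $\iota$ small; if $\eta_0$ is Lipschitz, any $\iota>0$ is allowed. At small scales this gauge dominates the standard one. By (ii), the resulting solution is the one in Theorem 1.

For $r=t^{1/3}$ and $x=(y,z)\in\Sigma_t$, put
$$b(x)=\beta^{9/2}_{\Sigma_t}(x,r)+r^{-n}|(\Omega^-_t\triangle\Omega^-_0)\cap B_r(x)| .$$
Then $[b]_r\le C\varepsilon$, so $b\le C\varepsilon/\omega$. Hence the tangent half-space at $x$ and $\{z<\ell_{y,r}\}$ differ in $B_r(x)$ by a volume of at most $C\varepsilon r^n/\omega$. It follows that
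$$|\nu(x)-\nu_\ell|+r^{-1}\operatorname{dist}(x,\operatorname{graph}\ell_{y,r})\le C\varepsilon/\omega, \tag{6.3}$$
where $\nu_\ell$ is the upward normal to the graph of $\ell_{y,r}$. Since $\nu_\ell\cdot e_n=1/\omega$, we obtain
$$\nu\cdot e_n\ge\frac1{2\omega},\qquad|z-\eta_0(y)|\le C\varepsilon r\qquad\text{on }\Sigma_t .$$

The connected sets $\{C\varepsilon r<\pm(z-\eta_0)<R\}$ avoid $\Sigma_t$. By the volume bound they lie in $\Omega_t^\pm$. So every vertical line meets $\Sigma_t$. Every crossing goes from $\Omega_t^-$ to $\Omega^+_t$, so there is exactly one. Thus $\Sigma_t$ is the graph of a smooth function $\eta(t)$, and (6.3) gives
$$|\nabla\eta(t)-\nabla\eta_r|\le C\varepsilon\omega. \tag{6.4}$$

**Lipschitz data.** The slope bound follows from (6.4). If $\nabla\eta_0$ is uniformly continuous, we can repeat the argument with arbitrarily small $\varepsilon$ at sufficiently small scales. Then (6.4) gives $\nabla\eta(t)\to\nabla\eta_0$ uniformly.

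For the $H^1$ statement, write
$$|\nabla\eta(t)-\nabla\eta_r|\le|\nabla\eta(t)-\vartheta_r*\nabla\eta(t)|+|\nabla\vartheta_r*(\eta(t)-\eta_0)|.$$
The right side is at most $C'\sup b$, where the supremum is over points within distance $C'r$, and $C'$ depends on the slope but not on $\iota$. Hence $\|\nabla\eta(t)-\nabla\eta_r\|_2\le C'\varepsilon/\iota$ for small $t$. Since $\iota$ is arbitrary, $\nabla\eta(t)\to\nabla\eta_0$ in $L^2$.

Convergence of $\eta(t)$ in $L^2$ follows from this, from convergence in $\mathbf d$, and from Poincaré's inequality on unit cubes. Continuity at positive times follows from continuity in $\mathbf d$ and the higher-order bounds. ∎

## 7. Instant overturning: proof of Theorem 3

For small $\kappa>0$, set
$$\eta_0^\kappa(y)=\chi(y)\Big(\frac{y_1}{\kappa^2}+\chi_1(y)\Big(\frac1{\kappa+\kappa^2}-\frac1{\kappa^2}\Big)(y_1)_+\Big).$$
Here $\chi,\chi_1$ are cutoffs with values in $[0,1]$, with $\chi_1=1$ near $0$ and $\chi=1$ near $\operatorname{supp}\chi_1$. Their supports are so small that $|\eta^\kappa_0|<1/2$. Near the origin, the lower phase is the wedge
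$$\{y_1>\kappa^2z+\kappa z_+\}.$$

At every nonsmooth point, both limiting normals are within $C\kappa$ of $-e_1$. So over every sufficiently small disc, the vectors $(-\nabla\eta_0^\kappa,1)$ lie in a convex cone of aperture $C\kappa$. Mollification at small scales preserves this property. Together with (6.2), this shows that the graph of $\eta^\kappa_0$ and the graphs of its fine mollifications lie in one class $\mathcal R(C\kappa,R_\kappa,N_\kappa)$.

Suppose that, along a sequence $\kappa\to0$, there are arbitrarily small times at which $\nu\cdot e_n\ge0$ on the whole interface. Rescale one such time to $1$. Choose it so small that, after rescaling, the datum is the exact wedge in $B_{1/\kappa}$, the flatness radius exceeds $1/\kappa$, and $|\varrho|\le\kappa^2$.

By Theorem 1, on any fixed compact set and for small $\kappa$, the rescaled solutions are graphs $y_1=\kappa u_\kappa(t,y_2,\dots,y_d,z)$. For $0<t\le1$ they satisfy
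$$|u_\kappa-z_+|\le Ct^{1/3}+\kappa|z|,\qquad|\nabla^mu_\kappa|\le C_mt^{(1-m)/3}\quad(m\ge1).$$
By Lemma 6, $\kappa^{-1}\nabla q$ satisfies uniform Morrey and piecewise Hölder bounds, locally uniformly in $t>0$. Hence a subsequence of $u_\kappa$ converges to a limit $u$, locally uniformly for $t>0$ and with all spatial derivatives.

For each $t>0$, any limit of $\kappa^{-1}\nabla q$ solves the planar transmission problem whose jump is the linearized curvature. It also satisfies the growth condition in (G). By the uniqueness in Lemma 5, it is given by the Poisson extensions of that jump. Therefore
$$\partial_tu=|D|\Delta u .$$
The difference $u-e^{-t|D|^3}z_+$ is a bounded solution of this equation, of size $O(t^{1/3})$. Since $e^{-t|D|^3}$ is uniformly bounded on $L^\infty$, the difference vanishes. Thus
$$\partial_zu(1,\cdot)=\Theta(z):=\int_{-\infty}^z\mathcal K,\qquad\widehat{\mathcal K}(\xi)=e^{-|\xi|^3}\quad(\xi\in\mathbb R).$$

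The kernel $\mathcal K$ is even and is $O(|z|^{-4})$. Its second moment vanishes because $\widehat{\mathcal K}''(0)=0$. Hence
$$\int_{-\infty}^0|z|\,\Theta(z)\,dz=\frac12\int_{-\infty}^0z^2\mathcal K(z)\,dz=0 .$$
Since $\Theta(0)=1/2$, the function $\Theta$ is negative somewhere. But $\nu\cdot e_n$ has the sign of $\partial_zu_\kappa$, which is a contradiction.

So for small $\kappa$, the solution starting from $\eta_0=\eta_0^\kappa$ is overturned at all small positive times.

Fix such a time $t$. By Theorem 1(c) and the uniform curvature bounds, the solutions with mollified data converge smoothly to $\Sigma_t$. For sufficiently fine mollifications they are therefore overturned at time $t$. By (5.1) and Proposition 11(ii), they coincide with the smooth graph solutions for as long as the latter exist. Since $t$ can be taken arbitrarily small, the lifespans of the graph solutions tend to zero. ∎
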